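\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sG}{{}^{\sigma}G}
\newcommand{\spi}{{}^{\sigma}\pi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Galois conjugates of discrete series cusp forms}
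\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The effect of $\Aut(\C)$ on cusp forms that generate a given discrete series
representation was determined by Blasius, Harris, and Ramakrishnan for groups
that have a Shimura variety. In this paper we determine it for every adjoint group
with discrete series, Hermitian or not, when the weight is off the non-compact
walls. The conjugate form is cuspidal, has the same multiplicity, and generates
an explicit discrete series representation of an explicit inner form. For inner
forms of split groups over $\Q$ neither the group nor the representation changes,
so that Hecke polynomials are rational for each discrete series separately. In
arbitrary weight the same law is proved for an alternating sum of multiplicities.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

\noindent Most of what is known about the arithmetic of automorphic forms is
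borrowed from geometry. A holomorphic form is a section of a vector bundle on a
variety over a number field, and so its conjugate by $\sigma\in\Aut(\C)$ is again
a holomorphic form. Many groups, such as $G_2$, $F_4$, $E_8$, and most orthogonal
groups, have discrete series representations but no Hermitian symmetric space.
The complex manifolds that carry their discrete series forms are not algebraic,
\cite{GRT}, and there is no evident reason for conjugation to respect the
archimedean type of such a form.

Whether it does so is the subject of this paper. Let $m_G(\delta\otimes\pi_f)$ be
the multiplicity in the cuspidal spectrum of $G$ of a representation whose
archimedean component $\delta$ is in the discrete series. In regular weight the
rational structure on Betti cohomology, used as by Clozel for $GL_n$ in
\cite{Clozel}, controls the conjugates of the \emph{sum} of these multiplicities
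over all $\delta$ with a given infinitesimal character. It does not separate the
terms, of which there are $3$ for split $G_2$ and $135$ for split $E_8$. For
Shimura varieties the terms are separated by coherent cohomology, and the question
was answered by Blasius, Harris, and Ramakrishnan in \cite{BHR}. Outside of this
case, the endoscopic classification of \cite{Arthurbook} offers an approach for
classical groups, and Pollack has shown in \cite{Pollack} that quaternionic cusp
forms on exceptional groups have bases with algebraic Fourier coefficients. The
latter concerns one special family of discrete series, and we know of no result
for a general group or a general $\delta$.

We treat all adjoint groups over $\Q$, and hence over totally real fields. Their
discrete series $\delta(\lambda,\eps)$ are indexed by a dominant weight $\lambda$
and a marking $\eps$ of the simple roots as compact or non-compact, and $\sigma$
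acts on both through the Dynkin diagram. There is an inner form $\sG$ with the
same finite adelic points as $G$, and the main result, Theorem \ref{main}, is that
\begin{align}
	m_G\big(\delta(\lambda,\eps)\otimes\pi_f\big)
	= m_{\sG}\big(\delta(\sigma\lambda,\sigma\eps)\otimes\spi_f\big)
	\label{introlaw}
\end{align}
whenever $\lambda$ is orthogonal to no non-compact simple root. Nothing is assumed
about $\pi_f$ or about the $\Q$-rank of $G$. For the remaining weights we do not
prove (\ref{introlaw}) in full. We prove it with $m_G$ replaced by an alternating
sum of multiplicities (Theorem \ref{index}), and as it stands when $\sG=G$ and
$\pi_f$ occurs only alongside discrete series. Some condition on the centre is
necessary, see Remark \ref{SL2}.

The argument is modelled on the identity $\sigma(\chi(g))=\chi(g^a)$ for
characters of finite groups. After the groundwork of Sect.~\ref{ds}, we show in
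Sect.~\ref{char} that the character of $\delta$ satisfies
$\sigma(\Theta_{\delta}(\gamma))=\Theta_{\delta}(\gamma^{\sigma})$ at the rational
elements $\gamma$ that enter the trace formula, where $\gamma^{\sigma}\in G(\R)$
is obtained by conjugating eigenvalues. In Sect.~\ref{conj} the adele that is
$\gamma^{\sigma}$ at infinity and $\gamma$ elsewhere is shown to be conjugate to
a rational element of $\sG$. The cocycle used for this is the one from Langlands'
conjugation of Shimura varieties, \cite{Langlands}, \cite{Milne}; our observation
is that it needs neither a Shimura datum nor an elliptic torus. The regular terms
of Arthur's trace formulas for $G$ and $\sG$ are then matched in
Sect.~\ref{trace}. Singular terms are avoided altogether by the use of regular
Iwahori functions, a device of Flicker's from \cite{Flicker}, and
Sect.~\ref{mult} shows that these functions suffice.

\section{Discrete series and cusp forms}
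\label{ds}

We first fix notation. Write $\A=\R\times\A_f$ for the adeles of $\Q$, let
$\Qb\subseteq\C$, put $\Gamma=\Gal(\Qb/\Q)$, and let $c\in\Gamma$ be complex
conjugation. An element $\sigma\in\Aut(\C)$ acts on $\Gamma$-modules through its
restriction to $\Qb$. Throughout, $G$ is a connected semisimple group over $\Q$ of
adjoint type such that $G_{\R}$ has a compact maximal torus. The Haar measure on
$G(\A_f)$ is chosen to give rational volume to compact open subgroups. If $\pi_f$
is an irreducible admissible representation of $G(\A_f)$ then put
$\spi_f:=\pi_f\otimes_{\C,\sigma}\C$, so that
\begin{align}
	\tr\spi_f(h)=\sigma(\tr\pi_f(h)) \label{traceconj}
\end{align}
for any $\Q$-valued $h\in C_c^{\infty}(G(\A_f))$.

Given a maximal torus $T$ in a Borel subgroup $B$ of $G_{\C}$, the lattice
$X^*(T)$ with its set of simple roots is canonically independent of $(T,B)$; call
it $(X,\Delta)$. Since $G$ is adjoint, $\Delta$ is a basis of $X$. The group
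$\Gamma$ acts on $X$ by permuting $\Delta$, and the action is the same for all
inner forms of $G$. An automorphism of $G_{\C}$ is inner exactly when it acts
trivially on $X$. Half the sum of the positive roots is denoted $\rho$.

A root $\alpha$ of a maximal torus over $\R$ is \emph{real} if $c\alpha=\alpha$
and \emph{imaginary} if $c\alpha=-\alpha$. In the latter case a root vector
satisfies $[X_{\alpha},\overline{X}_{\alpha}]=\kappa H_{\alpha}$ with
$\kappa\in\R^{\times}$, and $\alpha$ is \emph{compact} if $\kappa<0$. The function
that is $0$ on compact and $1$ on non-compact imaginary roots extends to a
homomorphism from the lattice they span to $\Z/2\Z$, called the \emph{grading}.
The following is well known, but it is where adjointness enters and so we include
a proof.

\begin{lemma}\label{realiso}
For $i=1,2$ let $G_i$ be an adjoint group over $\R$ with a maximal $\R$-torus
$T_i$. Let $s:T_1\to T_2$ be an $\R$-isomorphism that matches the roots and the
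gradings. Then $s$ extends to an $\R$-isomorphism $G_1\to G_2$.
\end{lemma}

\begin{proof}
Extend $s$ to an isomorphism $\varphi_0$ over $\C$. Then
$\varphi_0^{-1}\overline{\varphi}_0$ is trivial on $T_1$, so it is $\Int(z)$ for a
unique $z\in T_1(\C)$, and $z\bar{z}=1$. If $z=y^{-1}\bar{y}$ with $y\in T_1(\C)$
then $\varphi_0\circ\Int(y^{-1})$ is defined over $\R$. So we must show that $z$
is trivial in $H^1(\R,T_1)$.

Let $Z$ be the intersection of the kernels of the imaginary roots. The torus
$T_1/Z$ is compact and these roots generate its character group. For an imaginary
root $\alpha$ the number $\alpha(z)$ is real, and twisting by $z$ multiplies
$\kappa$ by $\alpha(z)^{-1}$. As the gradings agree we have $\alpha(z)>0$, and
therefore $z$ is trivial in $H^1(\R,T_1/Z)$.

It remains to see that $H^1(\R,Z)=0$. A generic cocharacter of the split part of
$T_1$ defines a real parabolic subgroup $MN$, where the roots of $M$ are the
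imaginary ones. Choose a Borel subgroup of $(MN)_{\C}$ containing $T_1$. The simple
roots outside $M$ restrict to a basis of $X^*(Z)$. This basis consists of the
indecomposable elements of the monoid generated by the restrictions of the roots
in $N$, so it is permuted by $c$. Hence $Z$ is an induced torus, and Hilbert's
Theorem 90 applies.
\end{proof}

Take a compact maximal torus $S\subseteq G_{\R}$ and a Borel subgroup
$B\supseteq S_{\C}$. The grading is then a homomorphism $\eps:X\to\Z/2\Z$. It runs
over an orbit of the Weyl group as $B$ varies and, by Lemma \ref{realiso}, it
determines $(S,B)$ up to conjugation by $G(\R)$. For a dominant $\lambda\in X$ let
$\delta^0$ be the discrete series representation of the identity component
$G(\R)^0$ with Harish-Chandra parameter $\lambda+\rho$ relative to $(S,B)$, and put
\[
	\delta(\lambda,\eps):=\operatorname{Ind}_{G(\R)^0}^{G(\R)}\delta^0.
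\]
This is irreducible, and every discrete series representation of $G(\R)$ is of
this form for a unique pair $(\lambda,\eps)$.

Let $\delta=\delta(\lambda,\eps)$ and let $f_{\delta}$ be a pseudo-coefficient of
$\delta^0$, \cite{CD}, extended by zero to $G(\R)$. It has trace $1$ on $\delta$
and trace $0$ on all other irreducible tempered representations. For an arbitrary
irreducible $\pi_{\infty}$ the trace of $f_{\delta}$ is the coefficient of
$\delta^0$ when the restriction of $\pi_{\infty}$ to $G(\R)^0$ is written in terms
of standard modules. So it is an integer, and it vanishes unless $\pi_{\infty}$
has infinitesimal character $\lambda+\rho$. With $m_{\mathrm{disc}}$ denoting
multiplicity in the discrete part of $L^2(G(\Q)\backslash G(\A))$, define
\[
	d_G(\delta,\pi_f):=\sum_{\pi_{\infty}}
	m_{\mathrm{disc}}(\pi_{\infty}\otimes\pi_f)\tr\pi_{\infty}(f_{\delta})\in\Z.
\]
At any fixed level this is non-zero for only finitely many $\pi_f$. By a theorem
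of Wallach, \cite{Wallach}, we have
$m_{\mathrm{disc}}(\delta\otimes\pi_f)=m_G(\delta\otimes\pi_f)$. The condition
\begin{align}
	\langle\lambda,\alpha^{\vee}\rangle>0\quad
	\text{for all $\alpha\in\Delta$ with $\eps(\alpha)=1$}
	\label{P}\tag{\textbf{P}}
\end{align}
removes the other terms of the sum. This goes back to Williams, \cite{Williams};
see also \cite{Dalal}.

\begin{lemma}\label{isolate}
If $(\lambda,\eps)$ satisfies (\ref{P}) then
$d_G(\delta,\pi_f)=m_G(\delta\otimes\pi_f)$ for all $\pi_f$.
\end{lemma}

\begin{proof}
Let $\pi_{\infty}$ be irreducible and unitary with
$\tr\pi_{\infty}(f_{\delta})\neq0$, and let $\pi^0$ be a constituent of its
restriction to $G(\R)^0$ on which $f_{\delta}$ has non-zero trace. By
\cite{Salamanca} we have $\pi^0=A_{\mathfrak{q}}(\lambda)$ for a $\theta$-stable
parabolic subalgebra $\mathfrak{q}=\mathfrak{l}+\mathfrak{u}$ containing the Lie
algebra of $S$, with $\lambda$ orthogonal to the roots of $\mathfrak{l}$. By
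Zuckerman's character formula, \cite[\S8]{AJ}, the discrete series among the
standard modules in the expression for $A_{\mathfrak{q}}(\lambda)$ are the
$A_{\mathfrak{b}}(\lambda)$ for $\theta$-stable Borel subalgebras
$\mathfrak{b}\subseteq\mathfrak{q}$. One of these is $\delta^0$, and the
corresponding $\mathfrak{b}$ has grading $\eps$. The simple roots of
$\mathfrak{l}$ relative to $\mathfrak{b}$ are orthogonal to $\lambda$, so they are
compact by (\ref{P}). Then all roots of $\mathfrak{l}$ are compact, whence
$\pi^0=\delta^0$ and $\pi_{\infty}=\delta$.
\end{proof}

\section{Algebraicity of character values}
\label{char}

An element $g\in G(\C)$ is \emph{strongly regular} if its centraliser is a maximal
torus $T$. For such a $g$ and $\sigma\in\Aut(\C)$ define $g^{\sigma}\in T(\C)$ by
\[
	\chi(g^{\sigma})=\sigma(\chi(g))\quad\text{for all $\chi\in X^*(T)$}.
\]
Then $g^{\sigma}$ is strongly regular and $(g^{\sigma})^{\sigma^{-1}}=g$. The map
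$g\mapsto g^{\sigma}$ commutes with all isomorphisms of algebraic groups over
$\C$, and in particular with conjugation. It is not the action of $\sigma$ on
matrix entries, and it usually moves rational elements.

For a maximal $\Q$-torus $T$ let $A_T$ and $T_a$ denote its maximal $\Q$-split and
$\Q$-anisotropic subtori. We call $T$ \emph{special} if $T_a(\R)$ is compact, and
we call $\gamma\in G(\Q)$ \emph{special} if its centraliser is a special torus.

\begin{lemma}\label{move}
Let $T$ be special and let $s$ be the automorphism of $T_{\C}$ that acts as
$\sigma$ on $X_*(T)$. Then $s$ is defined over $\R$, and for any strongly regular
$\gamma\in T(\Q)$ we have
\[
	\gamma^{\sigma}=s^{-1}(\gamma)\in\gamma\,T_a(\R).
\]
\end{lemma}

\begin{proof}
The decomposition $X_*(T)_{\Q}=X_*(A_T)_{\Q}\oplus X_*(T_a)_{\Q}$ is stable under
$\Gamma$, and $c$ acts by $1$ on the first summand and by $-1$ on the second. So
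$\sigma$ commutes with $c$, and $s$ is defined over $\R$. For $\chi\in X^*(T)$ we
have $\chi\circ s^{-1}=\sigma\chi$, and $(\sigma\chi)(\gamma)=\sigma(\chi(\gamma))$
as $\gamma$ is rational. Hence $\gamma^{\sigma}=s^{-1}(\gamma)$. Finally
$\sigma^{-1}-1$ maps $X_*(T)$ into $X_*(T_a)$, so $t\mapsto s^{-1}(t)t^{-1}$ is an
$\R$-homomorphism $T\to T_a$.
\end{proof}

Let $\Theta_{\delta}$ be the character of $\delta=\delta(\lambda,\eps)$, viewed as
a function on the regular elements of $G(\R)$. It vanishes off $G(\R)^0$, and on
$G(\R)^0$ it is a finite sum of discrete series characters. We need only its
general shape, for which see also \cite[Ch.~X]{Knapp}.

\begin{theorem}[Harish-Chandra, \cite{HC}; Hecht--Schmid, \cite{HS}]\label{HCthm}
Let $T$ be a maximal $\R$-torus with a choice of positive roots, and let $T(\R)'$
be the set of $t\in T(\R)$ such that $\alpha(t)\neq1$ for all real roots $\alpha$.
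Then
\[
	N(t):=\Theta_{\delta}(t)\prod_{\alpha>0}\big(1-\alpha(t)^{-1}\big)
\]
extends analytically to $T(\R)'$. On each connected component of $T(\R)'$ it is an
integral linear combination of quasi-characters of $T(\R)$ whose differentials are
of the form $w(\lambda+\rho)-\rho$, with $w$ in the Weyl group.
\end{theorem}

\begin{proposition}\label{charconj}
If $\gamma\in G(\Q)$ is special then
$\sigma(\Theta_{\delta}(\gamma))=\Theta_{\delta}(\gamma^{\sigma})$ for all
$\sigma\in\Aut(\C)$.
\end{proposition}

\begin{proof}
Let $T$ be the centraliser of $\gamma$. Since $c$ acts by $-1$ on $X_*(T_a)$, the
real roots are trivial on $T_a$. The compact torus $T_a(\R)$ is connected, so by
Lemma \ref{move} the elements $\gamma$ and $\gamma^{\sigma}$ lie in the same
component of $T(\R)'$. Each $w(\lambda+\rho)-\rho$ belongs to $X^*(T)$, and the
group of components of $T(\R)$ is killed by $2$. So each quasi-character in
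Theorem \ref{HCthm} is an algebraic character multiplied by a locally constant
sign. On the component in question we therefore have
\[
	\Theta_{\delta}(t)=\prod_{\alpha>0}\big(1-\alpha(t)^{-1}\big)^{-1}
	\sum_{\chi\in X^*(T)}n_{\chi}\chi(t),
\]
a finite sum with $n_{\chi}\in\Z$. Put $t=\gamma$ and apply $\sigma$.
\end{proof}

\section{Conjugate groups}
\label{conj}

An inner form $G'$ of $G$ is obtained by twisting the Galois action by a cocycle
with values in $G(\Qb)$, so that $G'_{\Qb}=G_{\Qb}$. Inner forms are classified
by $H^1(\Q,G)$, and the map
\begin{align}
	H^1(\Q,G)\to\prod_vH^1(\Q_v,G) \label{Hasse}
\end{align}
is injective by the Hasse principle for adjoint groups, \cite[Th.~6.22]{PR}.

\begin{definition}\label{conjdef}
A \emph{$\sigma$-conjugate} of $G$ is an inner form $G'$ for which there exist
\begin{enumerate}[(i)]
	\item an $\R$-isomorphism $\varphi:G_{\R}\to G'_{\R}$ that acts on $X$ as
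	$\sigma$;
	\item an isomorphism $\iota:G'(\A_f)\to G(\A_f)$ given by conjugation by an
	element of $G(\A_f\otimes\Qb)$.
\end{enumerate}
\end{definition}

Two $\sigma$-conjugates have the same image under (\ref{Hasse}), so there is at
most one up to isomorphism of inner forms. As $G$ is adjoint, $\varphi$ and
$\iota$ are unique up to conjugation by $G'(\R)$ and $G(\A_f)$ respectively. The
identifications that they give of conjugacy classes and of representations are
thus canonical. Note also that $G$ is a $\sigma^{-1}$-conjugate of $G'$.

\begin{theorem}[Tate, \cite{Tate}]\label{Tatethm}
For any torus $T$ over $\Q$ there is an exact sequence
\[
	H^1(\Q,T)\to\bigoplus_vH^1(\Q_v,T)\to X_*(T)_{\Gamma},
\]
whose last term is the group of coinvariants. If $\nu\in X_*(T)$ satisfies
$c\nu=-\nu$, then the class in $H^1(\R,T)$ of the cocycle $c\mapsto\nu(-1)$ is
sent to the class of $\nu$.
\end{theorem}

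\begin{proposition}\label{twist}
Let $T\subseteq G$ be a special torus. There exists a $\sigma$-conjugate $G'$ that
contains $T$ as a $\Q$-subtorus, with $\varphi$ and $\iota$ such that $\iota$ is
the identity on $T(\A_f)$ and
\[
	\varphi(\gamma^{\sigma})=\gamma
\]
for all strongly regular $\gamma\in T(\Q)$.
\end{proposition}

\begin{proof}
The imaginary roots of $T$ are those that are trivial on $A_T$. They are permuted
by $\Gamma$ and they are the roots of a Levi subgroup, so that the lattice they
span is a direct summand of $X^*(T)$. We may therefore choose $\mu\in X_*(T)$ such
that the grading of $G$ is $\alpha\mapsto\langle\alpha,\mu\rangle\bmod 2$. Put
\[
	\nu:=\sigma\mu-\mu\in X_*(T_a).
\]
Then $c\nu=-\nu$, and $\nu$ vanishes in $X_*(T)_{\Gamma}$. By Theorem
\ref{Tatethm} there is a cocycle $a:\Gamma\to T(\Qb)$ whose class is trivial at
every prime and is that of $c\mapsto\nu(-1)$ at infinity. Let $G'$ be the twist of
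$G$ by $a$. The Galois action on $T$ is unchanged, so $T\subseteq G'$.

As $a$ is trivial at every prime we have $a_{\tau}=b^{-1}\tau(b)$ for some
$b\in T(\A_f\otimes\Qb)$. Then $\iota=\Int(b)$ is as in Definition \ref{conjdef}
and is the identity on $T(\A_f)$.

Twisting by $\nu(-1)$ adds $\langle\alpha,\nu\rangle$ to the grading, so the
grading of $G'$ is $\alpha\mapsto\langle\alpha,\sigma\mu\rangle\bmod2$. The
$\R$-automorphism $s$ of Lemma \ref{move} carries a root $\alpha$ to
$\sigma\alpha$, and
$\langle\sigma\alpha,\sigma\mu\rangle=\langle\alpha,\mu\rangle$. So by Lemma
\ref{realiso} it extends to an $\R$-isomorphism $\varphi:G_{\R}\to G'_{\R}$. This
takes a Borel subgroup $B\supseteq T_{\C}$ to $\sigma(B)$ and acts as $\sigma$ on
$X^*(T)$, which is to say that it acts as $\sigma$ on $X$. Finally
$\varphi(\gamma^{\sigma})=s(s^{-1}(\gamma))=\gamma$.
\end{proof}

Special tori exist, since the regular elements of the real Lie algebra with
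compact centraliser form a non-empty open set, which contains rational points. So
$G$ has a $\sigma$-conjugate, and we denote it by $\sG$. From now on $\sG(\A_f)$
and $G(\A_f)$ are identified through a fixed $\iota$. By condition (i), $\varphi$
transports $\delta=\delta(\lambda,\eps)$ to the discrete series representation
\[
	{}^{\sigma}\delta:=\delta(\sigma\lambda,\sigma\eps)
\]
of $\sG(\R)$, where $\sigma\eps=\eps\circ\sigma^{-1}$.

\begin{remark}\label{same}
If $\sigma\eps$ is in the Weyl orbit of $\eps$, then Lemma \ref{realiso} gives an
automorphism of $G_{\R}$ that acts on $X$ as $\sigma$. In this case $\sG=G$ and
$\iota$ can be taken to be the identity. This always holds if $G$ is an inner form
of a split group, as $\Gamma$ then acts trivially on $X$. If instead $G$ is
obtained by restriction of scalars from an odd special orthogonal group over a
totally real field, then $\sG$ is obtained by permuting the signatures among the
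real places.
\end{remark}

\section{The trace formula}
\label{trace}

Call $h\in C_c^{\infty}(G(\A_f))$ \emph{regular} if there is a prime $p$ such that
every element in the support of $h$ has strongly regular $p$-component. If
$\gamma$ is special with centraliser $T$ then $T(\Q)$ is discrete and cocompact in
$T(\A_f)$, and we put
\[
	O(\gamma,h):=(-1)^{\dim A_T}\int_{T(\Q)\backslash G(\A_f)}
	h(x^{-1}\gamma^{-1}x)\,dx.
\]
If $h$ is bi-invariant under a compact open subgroup $K$, then this is a finite
sum of values of $h$ with the weights
$\pm\Vol(K)/|T(\Q)\cap xKx^{-1}|$. So it is rational when $h$ is $\Q$-valued.

\begin{theorem}[Arthur]\label{Arthurthm}
If $h$ is regular then
\[
	\sum_{\pi_f}d_G(\delta,\pi_f)\tr\pi_f(h)
	=\sum_{\gamma}\Theta_{\delta}(\gamma)\,O(\gamma,h),
\]
where $\gamma$ runs over the $G(\Q)$-conjugacy classes of special elements. Both
sums are finite.
\end{theorem}

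\begin{proof}
The main formula of \cite{Arthurlef} is for the sum over a packet, but stability
is used there only for singular $\gamma$. We recall the steps that we need.

Apply the invariant trace formula to $f=f_{\delta}h$. The function $f_{\delta}$ is
cuspidal, so the spectral side reduces to its discrete part,
\cite[Th.~7.1(a)]{Arthurinv}. As $\lambda+\rho$ is regular this is the trace of
$f$ on the discrete spectrum, \cite[\S3]{Arthurlef}, which is the left-hand side.

The geometric side is the finite sum
\[
	\sum_M\frac{|W_0^M|}{|W_0^G|}\sum_{\gamma}a^M(S,\gamma)I_M(\gamma,f)
\]
over Levi subgroups $M$ containing a fixed minimal one and over classes $\gamma$
in $M(\Q)$, where here $S$ is a large finite set of places. Cuspidality of
$f_{\delta}$ gives
$I_M(\gamma,f)=I_M(\gamma,f_{\delta})I_M^M(\gamma,h_M)$, in which the last factor
is the normalised orbital integral of the constant term of $h$,
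\cite[\S6]{Arthurlef}. As $h$ is regular, this factor vanishes unless $\gamma$ is
strongly regular in $G$. If it is, with centraliser $T$ and Weyl discriminant
$D(\gamma)$, then
\[
	I_M^M(\gamma,h_M)=|D(\gamma)|_{\A_f}^{\frac12}
	\int_{T(\A_f)\backslash G(\A_f)}h(x^{-1}\gamma x)\,dx.
\]
The coefficient $a^M(S,\gamma)$ vanishes unless $M$ is the centraliser of $A_T$,
and it then equals $\Vol(T(\Q)A_T(\R)^0\backslash T(\A))$,
\cite[Th.~8.2]{Arthurorb}. For this $M$ the term $I_M(\gamma,f_{\delta})$ vanishes
unless $T$ is special, in which case
\[
	I_M(\gamma,f_{\delta})=(-1)^{\dim A_T}\Vol\big(T(\R)/A_T(\R)^0\big)^{-1}
	|D(\gamma)|_{\R}^{\frac12}\,\Theta_{\delta}(\gamma^{-1}),
\]
see \cite[\S4]{Arthurlef} and \cite[Th.~5.1]{Arthurell}. The discriminants cancel
by the product formula, and the quotient of the two volumes is
$\Vol(T(\Q)\backslash T(\A_f))$. The factors $|W_0^M|/|W_0^G|$ sum to $1$ over the
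pairs $(M,\gamma)$ that belong to one strongly regular $G(\Q)$-class. Replacing
$\gamma$ by $\gamma^{-1}$ gives the right-hand side.
\end{proof}

\begin{proposition}\label{traceequiv}
If $h$ is regular and $\Q$-valued then, for any $\sigma\in\Aut(\C)$,
\[
	\sum_{\pi_f}d_G(\delta,\pi_f)\tr\spi_f(h)
	=\sum_{\pi_f}d_{\sG}({}^{\sigma}\delta,\pi_f)\tr\pi_f(h).
\]
\end{proposition}

\begin{proof}
Let $\mathcal{C}(G)$ be the set of conjugacy classes of $G(\A)$ that contain a
special element. If $\gamma$ is special with centraliser $T$, then the
$G(\Q)$-classes in its $G(\A)$-class correspond to those elements of
\[
	\ker^1(\Q,T):=\ker\Big(H^1(\Q,T)\to\prod_vH^1(\Q_v,T)\Big)
\]
that are trivial in $H^1(\Q,G)$. By (\ref{Hasse}) all of them are. These
$G(\Q)$-classes contribute equally to Theorem \ref{Arthurthm}, whose right-hand
side is therefore
\begin{align}
	\sum_{[\gamma]\in\mathcal{C}(G)}|\ker^1(\Q,T)|\,
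	\Theta_{\delta}(\gamma)\,O(\gamma,h). \label{adelicsum}
\end{align}

Send the class of $\gamma$ to the class of
$(\varphi(\gamma^{\sigma}),\iota^{-1}(\gamma))$ in $\sG(\R)\times\sG(\A_f)$. This
depends only on the $G(\A)$-class of $\gamma$, and not on the choices of $\varphi$
and $\iota$. Making the choices of Proposition \ref{twist}, we see that it is the
class of the special element $\gamma'\in\sG(\Q)$ given by $\gamma\in T(\Q)$ and
the inclusion $T\subseteq\sG$. So we have a map
$\mathcal{C}(G)\to\mathcal{C}(\sG)$. It is a bijection, because the same
construction for $\sG$ and $\sigma^{-1}$ is inverse to it.

The elements $\gamma$ and $\gamma'$ have the same centraliser $T$, and they are
conjugate in $G(\A_f)$ by an element that matches the two copies of $T(\Q)$. Hence
$O(\gamma',h)=O(\gamma,h)\in\Q$. By Proposition \ref{charconj},
\[
	\Theta_{{}^{\sigma}\delta}(\gamma')
	=\Theta_{{}^{\sigma}\delta}(\varphi(\gamma^{\sigma}))
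	=\Theta_{\delta}(\gamma^{\sigma})=\sigma(\Theta_{\delta}(\gamma)).
\]
So $\sigma$ takes the sum (\ref{adelicsum}) for $(G,\delta)$ to that for
$(\sG,{}^{\sigma}\delta)$, term by term. Now apply Theorem \ref{Arthurthm} to both
groups and use (\ref{traceconj}).
\end{proof}

\section{Multiplicities}
\label{mult}

The two sides of Proposition \ref{traceequiv} are infinite sums of characters when
the level is allowed to vary, so it is not automatic that regular functions
determine their coefficients. The first subsection supplies enough regular
functions of a fixed level, and the second gives the main results.

\subsection{Regular Iwahori functions}

Let $p$ be a prime at which $G$ is split. Let $B=TN$ be a Borel subgroup of the
split model of $G$ over $\Z_p$, with $T$ a split torus, and let
$I\subseteq G(\Z_p)$ be the corresponding Iwahori subgroup. Let $T^+$ be the
semigroup of elements $\mu(p)$ with $\mu\in X_*(T)$ strictly dominant, and for
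$t\in T^+$ let $h_t$ be the characteristic function of $ItI$.

Every element of $ItI$ is conjugate to an element of $tT(\Z_p)$, see
\cite{Casselman} and \cite{Flicker}. Such an element is strongly regular, since
$\mu$ has trivial stabiliser in the Weyl group. For an irreducible representation
$\pi_p$ and an unramified character $\chi$ of $T(\Q_p)$, let $e(\chi,\pi_p)$ be
the multiplicity of $\chi$ in the normalised Jacquet module of $\pi_p$. Then, by
\cite{Casselman},
\begin{align}
	\tr\pi_p(h_t)=v(t)\sum_{\chi}e(\chi,\pi_p)\chi(t), \label{jacquet}
\end{align}
where $v(t)>0$ does not depend on $\pi_p$.

\begin{lemma}\label{exponent}
Let $\pi_p^0$ be an irreducible representation with a non-zero $G(\Z_p)$-fixed
vector. There is an unramified character $\chi$ such that $e(\chi,\pi_p^0)>0$ and
$e(\chi,\pi_p)=0$ for all other irreducible $\pi_p$.
\end{lemma}

\begin{proof}
Choose $\chi$ such that $\pi_p^0$ is the spherical constituent of the normalised
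induction $i_B^G\chi$ and $|\chi|$ is in the closed negative chamber. Let $P=LU$
be the standard parabolic subgroup whose simple coroots are those on which
$|\chi|$ is trivial, and put $\tau=i_{B\cap L}^L\chi$. This is a twist of a
unitary unramified principal series. As $G$ is adjoint the centre of $L$ is
connected, so semisimple elements of the dual group of $L$ have connected
centralisers. Hence the stabiliser of $\chi$ in the Weyl group of $L$ is generated
by the reflections in those roots $\alpha$ with $\chi(\alpha^{\vee}(p))=1$. By
Kato's criterion, \cite[Th.~2.2]{Kato}, $\tau$ is irreducible.

By the Langlands classification $i_B^G\chi=i_P^G\tau$ has a unique irreducible
subrepresentation, namely the image of the convergent intertwining operator from
$i_{\overline{P}}^G\tau$. That operator multiplies the spherical vector by a
product of factors $(1-p^{-1}x)/(1-x)$ with $|x|<1$, so the subrepresentation is
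$\pi_p^0$. Since $T(\Q_p)$ is abelian, $e(\chi,\pi_p)>0$ if and only if $\chi$ is
a quotient of the Jacquet module. By Frobenius reciprocity this holds if and only
if $\pi_p$ embeds in $i_B^G\chi$.
\end{proof}

\subsection{Conjugation of cusp forms}

\begin{theorem}\label{index}
Let $\delta$ be any discrete series representation of $G(\R)$. Then
\[
	d_G(\delta,\pi_f)=d_{\sG}({}^{\sigma}\delta,\spi_f)
\]
for all $\sigma\in\Aut(\C)$ and all irreducible admissible representations $\pi_f$
of $G(\A_f)$.
\end{theorem}

\begin{proof}
Define $b(\spi_f):=d_G(\delta,\pi_f)-d_{\sG}({}^{\sigma}\delta,\spi_f)$. By
Proposition \ref{traceequiv} we have $\sum_{\pi_f}b(\pi_f)\tr\pi_f(h)=0$ for all
regular $\Q$-valued $h$, and we must show that $b=0$.

Fix $\pi_f^0$. The group $G$ is split at infinitely many primes, so we may choose
one, $p$, at which $\pi_f^0=\pi_p^0\otimes\pi^{0,p}$ is spherical. Choose a compact
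open subgroup $K^p$ away from $p$ that fixes a non-zero vector of $\pi^{0,p}$.
Take $h=h_th^p$, where $t\in T^+$ and $h^p$ is $\Q$-valued and bi-invariant under
$K^p$. This function is regular, and the representations that contribute lie in a
finite set independent of $t$ and $h^p$, as they have $IK^p$-fixed vectors. The
functions $h^p$ span the Hecke algebra of level $K^p$, whose irreducible
characters are linearly independent. Hence
\[
	\sum_{\pi_p}b(\pi_p\otimes\pi^{0,p})\tr\pi_p(h_t)=0
	\quad\text{for all $t\in T^+$}.
\]
The semigroup $T^+$ generates the group $T(\Q_p)/T(\Z_p)$, so distinct unramified
characters are linearly independent on it. By (\ref{jacquet}) we get
$\sum_{\pi_p}b(\pi_p\otimes\pi^{0,p})e(\chi,\pi_p)=0$ for every $\chi$. Taking the
character of Lemma \ref{exponent} gives $b(\pi_f^0)=0$.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a connected adjoint semisimple group over $\Q$, let
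$\delta(\lambda,\eps)$ be a discrete series representation of $G(\R)$, let $\pi_f$
be an irreducible admissible representation of $G(\A_f)$, and let
$\sigma\in\Aut(\C)$. Assume one of the following:
\begin{enumerate}[(i)]
	\item $(\lambda,\eps)$ satisfies (\ref{P});
	\item $\sigma\eps$ is in the Weyl orbit of $\eps$, and every $\pi_{\infty}$
	of infinitesimal character $\lambda+\rho$ with
	$m_{\mathrm{disc}}(\pi_{\infty}\otimes\pi_f)>0$ is in the discrete series.
\end{enumerate}
Then
\[
	m_G\big(\delta(\lambda,\eps)\otimes\pi_f\big)
	=m_{\sG}\big(\delta(\sigma\lambda,\sigma\eps)\otimes\spi_f\big).
\]
In particular, if $\delta(\lambda,\eps)\otimes\pi_f$ is cuspidal automorphic then
so is $\delta(\sigma\lambda,\sigma\eps)\otimes\spi_f$.
\end{theorem}

\begin{proof}
\textbf{(i)} The pair $(\sigma\lambda,\sigma\eps)$ also satisfies (\ref{P}). Apply
Lemma \ref{isolate} to both sides of Theorem \ref{index}.

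\textbf{(ii)} Here $\sG=G$ by Remark \ref{same}. The assumption on $\pi_f$ gives
$d_G(\delta,\pi_f)=m_G(\delta\otimes\pi_f)$, so by Theorem \ref{index} it is
enough to show that $(\sigma\lambda,\spi_f)$ satisfies the same assumption. Let
$V_{\lambda}$ be the algebraic representation of highest weight $\lambda$ and let
$K_{\infty}^0$ be maximal compact in $G(\R)^0$. By \cite{BC}, the $L^2$-cohomology
of the tower of locally symmetric spaces of $G$ with coefficients in
$V_{\lambda}^{\vee}$ is
\[
	\bigoplus_{\pi}m_{\mathrm{disc}}(\pi)\,
	H^*(\mathfrak{g},K_{\infty}^0;\pi_{\infty}\otimes V_{\lambda}^{\vee})
	\otimes\pi_f.
\]
By \cite{Salamanca} and \cite{VZ}, every unitary $\pi_{\infty}$ of infinitesimal
character $\lambda+\rho$ has non-zero cohomology, and this lies entirely in the
middle degree if and only if $\pi_{\infty}$ is in the discrete series. So the
assumption says that $\pi_f$ occurs in no other degree. By Nair's theorem,
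\cite{Nair}, the $L^2$-cohomology is isomorphic as a Hecke module to the middle
weighted cohomology of \cite{GHM}. The latter is defined topologically, so
$\sigma$ maps it, preserving degrees, onto the weighted cohomology with
coefficients in $V_{\sigma\lambda}^{\vee}$. Hence $\spi_f$ occurs there only in
the middle degree.
\end{proof}

For a compact open subgroup $K\subseteq G(\A_f)$ let
\[
	\mathcal{S}_{\delta}(G,K):=\operatorname{Hom}_{G(\R)}
	\big(\delta,L^2_{\mathrm{cusp}}(G(\Q)\backslash G(\A)/K)\big)
\]
be the space of cusp forms of type $\delta$ and level $K$. Let $\Q(\delta)$ be the
fixed field of the stabiliser of $(\lambda,\eps)$ in $\Gamma$. It is a number
field, and it is $\Q$ whenever $G$ is an inner form of a split group.

\begin{corollary}\label{rational}
Assume that $\delta=\delta(\lambda,\eps)$ satisfies (\ref{P}). For any $\Q$-valued
Hecke operator $h$ of level $K$, the characteristic polynomial of $h$ on
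$\mathcal{S}_{{}^{\sigma}\delta}(\sG,K)$ is obtained by applying $\sigma$ to that
on $\mathcal{S}_{\delta}(G,K)$. In particular the two spaces have the same
dimension, and the latter polynomial has coefficients in $\Q(\delta)$.
\end{corollary}

\begin{proof}
We have $\mathcal{S}_{\delta}(G,K)=\bigoplus_{\pi_f}m_G(\delta\otimes\pi_f)\pi_f^K$,
so the first claim follows from Theorem \ref{main}. If $\sigma$ fixes $\Q(\delta)$
then $\sG=G$ and ${}^{\sigma}\delta=\delta$ by Remark \ref{same}.
\end{proof}

\begin{remark}
We have $\Q(\delta)=\Q$ for all absolutely simple groups over $\Q$ of type $B_n$,
$C_n$, $G_2$, $F_4$, $E_7$, and $E_8$. Condition (\ref{P}) holds for every $\eps$
when $\lambda$ is regular, but it also allows very singular weights. For the
quaternionic discrete series of \cite{GW}, $\lambda$ is a multiple of the highest
root and the non-compact simple roots are those not orthogonal to that root. So
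(\ref{P}) holds for all of them with $\lambda\neq0$.
\end{remark}

\begin{remark}\label{SL2}
The analogue of Theorem \ref{index} is false for $SL_2$. If $p>3$ is a prime with
$p\equiv3\pmod4$, then the two conjugate representations of $SL_2(\mathbb{F}_p)$
of dimension $\frac{p-1}{2}$ occur in the cusp forms of weight $2$ for $\Gamma(p)$
with multiplicities that differ by the class number of $\Q(\sqrt{-p})$,
\cite{Hecke}. What fails is the first step of Proposition \ref{twist}, as the
grading is not given by a cocharacter of $SL_2$.
\end{remark}

\begin{thebibliography}{GHM94}

\bibitem[AJ87]{AJ}
J.~Adams \& J.~F.~Johnson,
`Endoscopic groups and packets of non-tempered representations',
{\em Compositio Mathematica}, \textbf{64} (1987), 271--309.

\bibitem[Ar86]{Arthurorb}
J.~Arthur,
`On a family of distributions obtained from orbits',
{\em Canadian Journal of Mathematics}, \textbf{38} (1986), 179--214.

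\bibitem[Ar88]{Arthurinv}
J.~Arthur,
`The invariant trace formula II. Global theory',
{\em Journal of the American Mathematical Society}, \textbf{1} (1988), 501--554.

\bibitem[Ar89]{Arthurlef}
J.~Arthur,
`The $L^2$-Lefschetz numbers of Hecke operators',
{\em Inventiones Mathematicae}, \textbf{97} (1989), 257--290.

\bibitem[Ar93]{Arthurell}
J.~Arthur,
`On elliptic tempered characters',
{\em Acta Mathematica}, \textbf{171} (1993), 73--138.

\bibitem[Ar13]{Arthurbook}
J.~Arthur,
{\em The Endoscopic Classification of Representations},
Colloquium Publications, \textbf{61}, Amer. Math. Soc. (2013).

\bibitem[BHR94]{BHR}
D.~Blasius, M.~Harris \& D.~Ramakrishnan,
`Coherent cohomology, limits of discrete series, and Galois conjugation',
{\em Duke Mathematical Journal}, \textbf{73} (1994), 647--685.

\bibitem[BC83]{BC}
A.~Borel \& W.~Casselman,
`$L^2$-cohomology of locally symmetric manifolds of finite volume',
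{\em Duke Mathematical Journal}, \textbf{50} (1983), 625--647.

\bibitem[Ca77]{Casselman}
W.~Casselman,
`Characters and Jacquet modules',
{\em Mathematische Annalen}, \textbf{230} (1977), 101--105.

\bibitem[Cl90]{Clozel}
L.~Clozel,
`Motifs et formes automorphes: applications du principe de fonctorialit\'e',
{\em Automorphic Forms, Shimura Varieties, and $L$-functions I},
Academic Press (1990), 77--159.

\bibitem[CD90]{CD}
L.~Clozel \& P.~Delorme,
`Le th\'eor\`eme de Paley--Wiener invariant pour les groupes de Lie r\'eductifs II',
{\em Annales Scientifiques de l'\'Ecole Normale Sup\'erieure}, \textbf{23} (1990),
193--228.

\bibitem[Da24]{Dalal}
R.~Dalal,
`Counting discrete, level-1, quaternionic automorphic representations on $G_2$',
{\em Journal of the Institute of Mathematics of Jussieu}, \textbf{23} (2024).

\bibitem[Fl90]{Flicker}
Y.~Z.~Flicker,
`Regular trace formula and base change for $GL(n)$',
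{\em Annales de l'Institut Fourier}, \textbf{40} (1990), 1--30.

\bibitem[GHM94]{GHM}
M.~Goresky, G.~Harder \& R.~MacPherson,
`Weighted cohomology',
{\em Inventiones Mathematicae}, \textbf{116} (1994), 139--213.

\bibitem[GRT14]{GRT}
P.~Griffiths, C.~Robles \& D.~Toledo,
`Quotients of non-classical flag domains are not algebraic',
{\em Algebraic Geometry}, \textbf{1} (2014), 1--13.

\bibitem[GW96]{GW}
B.~H.~Gross \& N.~R.~Wallach,
`On quaternionic discrete series representations, and their continuations',
{\em Journal f\"ur die reine und angewandte Mathematik}, \textbf{481} (1996),
73--123.

\bibitem[HC65]{HC}
Harish-Chandra,
`Invariant eigendistributions on a semisimple Lie group',
{\em Transactions of the American Mathematical Society}, \textbf{119} (1965),
457--508.

\bibitem[HS83]{HS}
H.~Hecht \& W.~Schmid,
`Characters, asymptotics and $\mathfrak{n}$-homology of Harish-Chandra modules',
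{\em Acta Mathematica}, \textbf{151} (1983), 49--151.

\bibitem[He30]{Hecke}
E.~Hecke,
`\"Uber das Verhalten der Integrale 1. Gattung bei Abbildungen, insbesondere in
der Theorie der elliptischen Modulfunktionen',
{\em Abhandlungen aus dem Mathematischen Seminar der Universit\"at Hamburg},
\textbf{8} (1930), 271--281.

\bibitem[Ka81]{Kato}
S.~Kato,
`Irreducibility of principal series representations for Hecke algebras of affine
type',
{\em Journal of the Faculty of Science, University of Tokyo, Section IA},
\textbf{28} (1981), 929--943.

\bibitem[Kn86]{Knapp}
A.~W.~Knapp,
{\em Representation Theory of Semisimple Groups},
Princeton University Press (1986).

\bibitem[La79]{Langlands}
R.~P.~Langlands,
`Automorphic representations, Shimura varieties, and motives. Ein M\"archen',
{\em Proceedings of Symposia in Pure Mathematics}, \textbf{33} (2) (1979),
205--246.

\bibitem[Mi83]{Milne}
J.~S.~Milne,
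`The action of an automorphism of $\C$ on a Shimura variety and a special point',
{\em Progress in Mathematics}, \textbf{35} (1983), 239--265.

\bibitem[Na99]{Nair}
A.~Nair,
`Weighted cohomology of arithmetic groups',
{\em Annals of Mathematics}, \textbf{150} (1999), 1--31.

\bibitem[PR94]{PR}
V.~Platonov \& A.~Rapinchuk,
{\em Algebraic Groups and Number Theory},
Academic Press (1994).

\bibitem[Po24]{Pollack}
A.~Pollack,
`Automatic convergence and arithmeticity of modular forms on exceptional groups',
preprint (2024).

\bibitem[Sa99]{Salamanca}
S.~A.~Salamanca-Riba,
`On the unitary dual of real reductive Lie groups and the
$A_{\mathfrak{q}}(\lambda)$ modules: the strongly regular case',
{\em Duke Mathematical Journal}, \textbf{96} (1999), 521--546.

\bibitem[Ta66]{Tate}
J.~Tate,
`The cohomology groups of tori in finite Galois extensions of number fields',
{\em Nagoya Mathematical Journal}, \textbf{27} (1966), 709--719.

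\bibitem[VZ84]{VZ}
D.~A.~Vogan \& G.~J.~Zuckerman,
`Unitary representations with non-zero cohomology',
{\em Compositio Mathematica}, \textbf{53} (1984), 51--90.

\bibitem[Wa84]{Wallach}
N.~R.~Wallach,
`On the constant term of a square integrable automorphic form',
{\em Operator Algebras and Group Representations II}, Pitman (1984), 227--237.

\bibitem[Wi85]{Williams}
F.~L.~Williams,
`Discrete series multiplicities in $L^2(\Gamma\backslash G)$ II. Proof of
Langlands' conjecture',
{\em American Journal of Mathematics}, \textbf{107} (1985), 367--376.

\end{thebibliography}
\end{document}
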